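\documentclass[11pt,a4paper]{scrartcl}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,algorithmic}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\eip}[1]{\mathrm{e}^{2\pi\mathrm{i}#1}}
\newcommand{\zb}[1]{\boldsymbol{#1}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Exact Quantum Query Algorithms from Diagonally Dominant Kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
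A method is presented which removes the error of a quantum query algorithm
completely.
If $T$ queries identify a member of an arbitrary finite family of oracles with
probability $3/4$, then $5T$ queries identify it with certainty.
The exact algorithm is built from the solution of an interpolation problem with
a diagonally dominant kernel matrix.
In particular, the hidden subgroup problem in every finite group $G$ is solved
exactly with $O(\log|G|)$ queries, which is optimal and replaces the bound
$O(\log^4|G|)$ of Ettinger, H{\o}yer and Knill.
For functions of bit strings which take each value at most $k$ times, the error
is removed at the cost of a factor $O(\log^2(2k))$.
Finally, the largest advantage of adaptive over non-adaptive phase estimation
with $M$ candidate phases and error $\eps$ is shown to be of order
$\min\{M,\log(1/\eps)\}$.
\end{abstract}

\section{Introduction}
We study the price of certainty in the quantum query model.
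A finite family of unitary operators $O_x$, $x\in S$, and a surjective function
$f:S\to Y$ are known, and $f(x)$ is to be found from few applications of the
unknown oracle $O_x$.
We write $Q_\eps(f)$ for the least number of queries which gives the right value
with probability at least $1-\eps$ for every $x\in S$.
The case $\eps=0$ is the \emph{exact} query complexity $Q_E(f)$.
If $f$ is injective, we speak of an \emph{identification problem}.
Learning a concept from membership queries, group testing, and phase estimation
with finitely many candidate phases are of this kind.

Majority voting gives $Q_\eps(f)=O(Q_{1/3}(f)\log(1/\eps))$, but never reaches
$\eps=0$.
For general $f$ this is unavoidable.
The OR of $n$ bits needs $n$ exact queries \cite{BBCMW}, although $O(\sqrt n)$
suffice with bounded error, and for phase estimation without a promise the
factor $\log(1/\eps)$ is necessary \cite{MaWo}.
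Exact algorithms have therefore been designed one problem at a time, see e.g.\
\cite{BrHo,MoZa,ImIv}.
For the identification of a bit string, a general bound comes from classical
simulation, which takes $O(Q_{1/3}(f)^2\log|S|)$ queries \cite{SeGo}.
A bound which is quadratic in $Q_{1/3}(f)$ and polylogarithmic in $|S|$ holds for
all partial Boolean functions \cite{AaBe}.

Two concrete gaps illustrate the situation.
The first concerns the hidden subgroup problem in a finite group $G$.
With bounded error, $O(\log|G|)$ queries suffice \cite{EHK99}, and this many are
needed for some groups \cite{KNP}.
The best exact bound for general $G$ that we know is $O(\log^4|G|)$, obtained by
Ettinger, H{\o}yer and Knill in 2004 \cite{EHK04}.
The second concerns phase estimation with a promise on the phase.
Linden and de Wolf \cite{LiWo} found sets of phases for which adaptive algorithms
save a factor of nearly two over non-adaptive ones, and they gave upper bounds on
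the possible saving.
To our knowledge, it was open whether the saving can be unbounded.

We close both gaps with an idea from scattered data interpolation.
Kunis and Potts \cite{KuPo} interpolate at separated nodes on the torus by means
of a localised kernel.
A packing argument shows that the kernel matrix is diagonally dominant, so that
interpolation is exact and stable, with bounds that do not depend on the number
of nodes.
Our starting point is that a bounded-error algorithm is itself a localised
kernel: its nodes are the oracles, and its values are the output probabilities.
No packing argument is needed, because probabilities sum to one.
We show that the solution of the interpolation problem can be turned into an
exact algorithm, and obtain
\begin{equation}\label{eq:main}
  Q_E(f)\le 5\,Q_{1/4}(f),\qquad Q_E(f)\le 9\,Q_{1/3}(f)
\end{equation}
for every identification problem.

The closest earlier argument is that of \cite{EHK04}, where a matrix of outcome
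probabilities is inverted as well.
There it is used to answer a single yes/no question exactly, starting from a very
small error, and the subgroup is then found by binary search.
We start from constant error and interpolate vector-valued data, so that the
whole answer appears at once.

The paper is arranged as follows.
Section~\ref{sect:exact} reduces exact computation to an interpolation problem
and states Algorithm~\ref{algo:exact}.
Section~\ref{sect:kernels} provides localised kernels on the torus and on the
Boolean cube.
Section~\ref{sect:main} contains the main results.
Theorem~\ref{thm:inj} gives \eqref{eq:main}, Theorem~\ref{thm:cluster} treats
functions which are not injective, and Corollary~\ref{cor:gap} determines the
largest advantage of adaptivity in phase estimation.
The hidden subgroup problem is settled in Theorem~\ref{thm:hsp} of
Section~\ref{sect:appl}, and Section~\ref{sect:concl} lists what remains open.

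\section{Exact algorithms and their reduction to interpolation}\label{sect:exact}
We fix the model in Definition~\ref{def:alg}.
Lemma~\ref{lem:unbiased} shows that an algorithm which is right on average can be
made right with certainty, and Lemma~\ref{lem:dom} recalls the stability estimate
by which such algorithms will be found.

\begin{definition}\label{def:alg}
A \emph{$T$-query algorithm} consists of a unit vector $\ket0$ in a
finite-dimensional Hilbert space, a unitary $A_x$, and a projective measurement
$(\Pi_i)_{i\in I}$.
The unitary $A_x$ is a product of $T$ queries and of arbitrary unitaries which do
not depend on $x$.
A query applies $O_x$ or $O_x^{-1}$ to one register, possibly controlled by a
qubit.
The outcome $i$ has probability
\[
  p_i(x):=\|\Pi_iA_x\ket0\|^2=\bra0A_x^{-1}\Pi_iA_x\ket0 .
\]
Let $(e_y)_{y\in Y}$ be the standard basis of the Euclidean space $\C^Y$.
The algorithm is \emph{unbiased for $f$ with amplitude $\alpha>0$} if there are
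vectors $v_i\in\C^Y$ with $\|v_i\|\le1$ such that
\begin{equation}\label{eq:interp}
  \sum_{i\in I}p_i(x)\,v_i=\alpha\,e_{f(x)}\qquad\text{for all }x\in S .
\end{equation}
\end{definition}

As usual, random choices and intermediate measurements can be deferred to the
final measurement, so we use them freely.
For bit strings $x\in\{0,1\}^n$ the oracle is
$O_x\ket{j,b}=\ket{j,b\oplus x_j}$.

Equation \eqref{eq:interp} is an interpolation problem with nodes $x$, basis
functions $p_i$, and bounded coefficients $v_i$.
Given a solution, we add an answer register $\C^Y\oplus\C\ket{*}$ and choose
unitaries $V_i$ on it with $V_i\ket{*}=v_i+\sqrt{1-\|v_i\|^2}\,\ket{*}$.
We set
\[
  B_x:=(A_x^{-1}\otimes\mathrm{Id})\Big(\sum_{i\in I}\Pi_i\otimes V_i\Big)
       (A_x\otimes\mathrm{Id}),
  \qquad
  P:=\ket0\bra0\otimes\sum_{y\in Y}e_ye_y^* .
\]
Algorithm~\ref{algo:exact} applies amplitude amplification \cite{BHMT} to $B_x$.

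\begin{algorithm}[ht]
  \caption{Exact evaluation}\label{algo:exact}
  Input: $r\in\N$, and an unbiased algorithm with amplitude
  $\sin\frac{\pi}{4r+2}$
  \begin{algorithmic}
    \STATE prepare $B_x\ket{0,*}$
    \FOR{$l=1,\dots,r$}
    \STATE apply
    $B_x\,(2\ket{0,*}\bra{0,*}-\mathrm{Id})\,B_x^{-1}\,(\mathrm{Id}-2P)$
    \ENDFOR
  \end{algorithmic}
  Output: the result of measuring the answer register
\end{algorithm}

\begin{lemma}\label{lem:unbiased}
Let $r\in\N$, and let a $T$-query algorithm be unbiased for $f$ with amplitude
$\alpha\ge\sin\frac{\pi}{4r+2}$.
Then $Q_E(f)\le(4r+1)T$.
In particular, $Q_E(f)\le5T$ if $\alpha\ge\frac12$, and $Q_E(f)\le9T$ if
$\alpha\ge\frac13$.
\end{lemma}

\begin{proof}
Let $\theta:=\pi/(4r+2)$.
After shrinking all $v_i$ by a common factor we have $\alpha=\sin\theta$.
The state $\Psi:=B_x\ket{0,*}$ satisfies
\[
  P\Psi=\ket0\otimes\sum_{i\in I}\bra0A_x^{-1}\Pi_iA_x\ket0\,v_i
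       =\sin\theta\;g,\qquad g:=\ket0\otimes e_{f(x)} .
\]
Hence $\Psi=\sin\theta\,g+\cos\theta\,b$ with a unit vector $b$ such that $Pb=0$.
On the real plane spanned by $g$ and $b$, one pass of the loop reflects first in
$b$ and then in $\Psi$, and so rotates by $2\theta$.
Since $(2r+1)\theta=\pi/2$, the final state is $g$.

The algorithm uses $B_x^{\pm1}$ exactly $2r+1$ times, at $2T$ queries each.
Its last operation $A_x^{-1}\otimes\mathrm{Id}$ does not touch the answer
register and can be omitted.
This leaves $(4r+1)T$ queries.
Finally, $\sin\frac\pi6=\frac12$ and $\sin\frac\pi{10}<\frac13$.
\end{proof}

The next estimate is classical, see \cite{Va}.
We need it for vector-valued data.

\begin{lemma}\label{lem:dom}
Let the square matrix $\zb K=(K(x,z))$ satisfy
$|K(x,x)|-\sum_{z\ne x}|K(x,z)|\ge\delta>0$ for all $x$.
Then for any vectors $b_x$ in a normed space, the system
$\sum_zK(x,z)v_z=b_x$ has a unique solution, and
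$\max_z\|v_z\|\le\delta^{-1}\max_x\|b_x\|$.
\end{lemma}

\begin{proof}
Let $(v_z)$ be a solution and let $\|v_x\|$ be maximal.
The equation with index $x$ gives $\|b_x\|\ge\delta\|v_x\|$.
For scalar data $b=0$ this shows that $\zb K$ is invertible.
\end{proof}

\section{Localised kernels}\label{sect:kernels}
On the torus $\T=\R/\mathbb{Z}$ we use the Fej\'er kernel.
Lemma~\ref{lem:pack} is the univariate packing estimate of \cite{KuPo}, and
Lemma~\ref{lem:zeros} uses it to prescribe zeros while keeping the Fourier
coefficients nonnegative.
Lemma~\ref{lem:cube} supplies Lagrange functions on the Boolean cube.

A subset of $\T$ is \emph{$q$-separated} if any two of its points have distance
at least $q$.
For $0<q\le\frac12$ we put
\begin{equation}\label{eq:fejer}
  N:=\Big\lceil\frac{3}{2q}\Big\rceil,\qquad
  F_N(t):=\Big(\frac{\sin\pi Nt}{N\sin\pi t}\Big)^2
         =\sum_{|k|<N}\frac{N-|k|}{N^2}\,\eip{kt}.
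\end{equation}
Note that $F_N(0)=1$, $2N-2<3/q$, and $N\le2/q$.

\begin{lemma}\label{lem:pack}
If $\X\subset\T$ is $q$-separated and $x\in\X$, then
$\sum_{y\in\X\setminus\{x\}}F_N(y-x)\le\frac38$.
\end{lemma}

\begin{proof}
We have $F_N(t)\le(2N|t|)^{-2}$ for $0<|t|\le\frac12$.
On either side of $x$, the $j$-th nearest node has distance at least $jq$.
The sum is thus at most $2\zeta(2)(2Nq)^{-2}\le\pi^2/27<\frac38$.
\end{proof}

\begin{lemma}\label{lem:zeros}
Let $Z=-Z\subset\T\setminus\{0\}$, and let $Z\cup\{0\}$ be $q$-separated.
Then there is an even trigonometric polynomial $R\ne0$ of degree less than $N$
which has nonnegative Fourier coefficients and vanishes on $Z$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:pack}, the matrix $\zb K=(F_N(z-z'))_{z,z'\in Z}$ differs from
the identity by at most $\frac38$ in the $\ell^1$ operator norm, and
$b=(F_N(z))_{z\in Z}$ has $\|b\|_1\le\frac38$.
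Hence $c:=\zb K^{-1}b$ is real with $\|c\|_1\le\frac35$, and $c_{-z}=c_z$ by
uniqueness.
The function
\[
  R(t):=F_N(t)-\sum_{z\in Z}c_zF_N(t-z)
\]
is even and vanishes on $Z$.
For $|k|<N$, its $k$-th Fourier coefficient is
$N^{-2}(N-|k|)\big(1-\sum_zc_z\cos2\pi kz\big)>0$.
\end{proof}

A \emph{conjunction of width $\ell$} is the indicator function of a subcube of
$\{0,1\}^n$ on which at most $\ell$ coordinates are fixed.
It can be evaluated with $\ell$ queries.
The following lemma is a dual form of the partial identification technique of
Wigderson and Yehudayoff \cite{WiYe}.

\begin{lemma}\label{lem:cube}
Let $Z\subset\{0,1\}^n$ with $|Z|\le k$, and let $\ell:=\lfloor\log_2k\rfloor$ and
$\Gamma:=2(2k)^\ell$.
For each $z\in Z$ there is a real combination $L_z=\sum_Ca_{z,C}\,C$ of
conjunctions of width $\ell$ such that
\[
  L_z(x)=\delta_{x,z}\quad\text{for }x\in Z,\qquad \sum_C|a_{z,C}|\le\Gamma .
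\]
\end{lemma}

\begin{proof}
We claim that for every nonzero $\phi\in\R^Z$ some conjunction of width $\ell$
satisfies $|\sum_{x\in Z}\phi(x)C(x)|\ge\|\phi\|_\infty/\Gamma$.
Start with $Z_0:=Z$, and let $\mu_j$ be the maximum of $|\phi|$ on $Z_j$, attained
at $x$.
If $|\sum_{Z_j}\phi|\ge\mu_j/2$, we stop.
Otherwise there is $x'\in Z_j\setminus\{x\}$ with $|\phi(x')|\ge\mu_j/(2k)$.
We split $Z_j$ by a coordinate in which $x$ and $x'$ differ, and let $Z_{j+1}$ be
a part with at most $|Z_j|/2$ elements.
It contains $x$ or $x'$, so $\mu_{j+1}\ge\mu_j/(2k)$.
The process stops after at most $\ell$ splittings, and the fixed coordinates
define the required conjunction.

If $\delta_{\cdot,z}/\Gamma$ were not in the convex hull of the functions
$\pm C|_Z$, a separating functional $\phi$ would satisfy
$\phi(z)/\Gamma>\max_C|\sum_x\phi(x)C(x)|$.
This contradicts the claim.
\end{proof}

\section{Removal of the error}\label{sect:main}
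We first let every value of $f$ be a single node, and then allow clusters of
nodes with a common value.
The last part deals with phases, where the kernel matrix of \cite{KuPo} appears
as the Gram matrix of quantum states.

\subsection*{The injective setting}
The following theorem is slightly more general than \eqref{eq:main}.
This form is needed for the hidden subgroup problem.

\begin{theorem}\label{thm:inj}
Let a $T$-query algorithm compute $f$ with error at most $\eps<\frac12$, and let
the distribution of its output depend on $x$ only through $f(x)$.
Then
\[
  Q_E(f)\le(4r+1)\,T\qquad\text{for every $r\in\N$ with }\quad
  \sin\frac{\pi}{4r+2}\le1-2\eps .
\]
In particular, $Q_E(f)\le5T$ for $\eps=\frac14$, and $Q_E(f)\le9T$ for
$\eps=\frac13$.
\end{theorem}

\begin{proof}
We may assume that all outputs lie in $Y$.
For $y,z\in Y$, let $K(y,z)$ be the probability of the output $z$ when $f(x)=y$.
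Each row of this matrix sums to one, and its diagonal entries are at least
$1-\eps$.
Thus Lemma~\ref{lem:dom} applies with $\delta=1-2\eps$.
It gives vectors $v_z\in\C^Y$ with $\|v_z\|\le1$ and
\[
  \sum_{z\in Y}K(y,z)\,v_z=(1-2\eps)\,e_y,\qquad y\in Y .
\]
This is \eqref{eq:interp} with $\alpha=1-2\eps$, and Lemma~\ref{lem:unbiased}
completes the proof.
\end{proof}

For injective $f$, every algorithm meets the assumption on the output
distribution.

\begin{corollary}\label{cor:id}
Every identification problem satisfies $Q_E(f)\le5\,Q_{1/4}(f)$ and
$Q_{1/3}(f)\le Q_E(f)\le9\,Q_{1/3}(f)$.
\end{corollary}

\begin{remark}
Neither constant can be replaced by a number below $2$.
An arbitrary string in $\{0,1\}^n$ is identified with $n/2+O(\sqrt n)$ queries
and error at most $\frac14$ \cite{vD}, whereas exact identification needs $n$
queries \cite{BBCMW}.
\end{remark}

\subsection*{The clustered setting}
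If several inputs share a value of $f$, a bounded-error algorithm need not tell
them apart, and the matrix of its output probabilities is no longer square.
We restore diagonal dominance by multiplying with the Lagrange functions of
Lemma~\ref{lem:cube}.

\begin{theorem}\label{thm:cluster}
There is an absolute constant $c$ with the following property.
If $S\subset\{0,1\}^n$ and $f:S\to Y$ takes each value at most $k$ times, then
\[
  Q_E(f)\le c\,Q_{1/3}(f)\,\log^2(2k).
\]
In particular, $Q_E(f)\le c\,Q_{1/3}(f)\log^2(2|S|)$ for every partial function.
\end{theorem}

\begin{proof}
We may assume that $f$ is not constant, so that $Q_{1/3}(f)\ge1$.
Let $\ell$ and $\Gamma$ be as in Lemma~\ref{lem:cube}.
For $z\in S$, let $L_z$ be the Lagrange function of $z$ in the set
$f^{-1}(f(z))$.
It satisfies $|L_z|\le\Gamma$ on the whole cube.
Put $\eps:=1/(4k\Gamma)$.
Majority voting gives an algorithm with error at most $\eps$ and
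$T=O(Q_{1/3}(f)\log^2(2k))$ queries.
Let $p_y(x)$, $y\in Y$, be its output probabilities, and define
\[
  K(x,z):=p_{f(z)}(x)\,L_z(x),\qquad x,z\in S .
\]
Then $K(x,x)\ge1-\eps$, and $K(x,z)=0$ if $z\ne x$ and $f(z)=f(x)$.
Therefore
\[
  \sum_{z\ne x}|K(x,z)|\le k\Gamma\sum_{y\ne f(x)}p_y(x)\le\frac14 ,
\]
and Lemma~\ref{lem:dom} applies with $\delta=\frac12$.
The residuals $b_x:=e_{f(x)}-\sum_yp_y(x)e_y$ have norm at most $2\eps$.
Hence there are $u_z\in\C^Y$ with
\[
  \sum_{z\in S}K(x,z)u_z=b_x\quad\text{for }x\in S,\qquad
  \|u_z\|\le4\eps=\frac1{k\Gamma}.
\]

Now run the algorithm and call its output $y$.
Then pick a pair $(z,C)$ with $f(z)=y$ with probability $|a_{z,C}|/(k\Gamma)$.
These probabilities sum to at most one.
If a pair is picked, evaluate $C(x)$ and assign to this outcome the vector
\[
  \tfrac12\big(e_y+k\Gamma\,\operatorname{sgn}(a_{z,C})\,C(x)\,u_z\big).
\]
Otherwise assign $\frac12e_y$.
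All these vectors have norm at most one, and their mean is
\[
  \frac12\sum_{y\in Y}p_y(x)\Big(e_y+\sum_{z\in f^{-1}(y)}L_z(x)u_z\Big)
  =\frac12\Big(\sum_{y\in Y}p_y(x)e_y+b_x\Big)=\frac12\,e_{f(x)} .
\]
Lemma~\ref{lem:unbiased} yields $Q_E(f)\le5(T+\ell)$.
\end{proof}

\begin{remark}\label{rem:logk}
A factor of order $\log k$ is necessary.
Let $n$ be a multiple of $4$, and let $f$ be the OR on the strings of weight $0$
or at least $3n/4$.
Then $k\le2^n$, and one query gives error at most $\frac14$.
For an exact $T$-query algorithm, the probability of the output $0$, averaged
over the strings of weight $w$, is a polynomial in $w$ of degree at most $2T$
\cite{BBCMW}.
It equals one at $w=0$ and has $n/4+1$ zeros.
Thus $Q_E(f)>n/8\ge\frac18\log_2k$.
\end{remark}

\subsection*{Results for separated phases}
Let $\X\subset\T$ consist of $M\ge2$ phases with minimal distance $q$.
The task is to identify $x\in\X$ from the gate
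$U_x=\operatorname{diag}(1,\eip{x})$, and we write $Q_\eps(\X)$ for its query
complexity.
A \emph{non-adaptive} algorithm applies $U_x^{\otimes T}\otimes\mathrm{Id}$ to a
fixed unit vector $\psi$ and measures the resulting state $\psi_x$.
The corresponding complexities are $Q^{\parallel}_\eps(\X)$ and
$Q^{\parallel}_E(\X)$.

Splitting $\psi$ by the Hamming weight $k$ of the $T$ query qubits shows that
\begin{equation}\label{eq:gram}
  \langle\psi_x,\psi_y\rangle=K(y-x),\qquad
  K(t)=\sum_{k=0}^Tw_k\,\eip{kt},\qquad w_k\ge0,\quad\sum_{k=0}^Tw_k=1 .
\end{equation}
Conversely, any such weights arise from
$\psi=\sum_k\sqrt{w_k}\,\ket{1^k0^{T-k}}$.
They are the damping factors of \cite{KuPo}.
We also use the standard fact that two families of vectors with the same Gram
matrix are related by an isometry.

Corollary~\ref{cor:id} already gives $Q_E(\X)=O(1/q)$.
The next proof shows more: two parallel rounds suffice, and no inverse is needed.

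\begin{theorem}\label{thm:adaptive}
For $0\le\eps\le\frac13$ we have
\[
  \frac1{6\pi q}\le Q_\eps(\X)\le Q_E(\X)\le\frac6q .
\]
The upper bound is attained by two rounds of parallel queries.
\end{theorem}

\begin{proof}
For two phases at distance $q$, each query differs by at most $2\pi q$ in norm.
The probability of any output therefore differs by at most $2\pi qT$.
For one output it must differ by at least $\frac13$, which proves the lower
bound.

For the upper bound, take $T=2N-2<3/q$ and $K(t)=\eip{(N-1)t}F_N(t)$ in
\eqref{eq:gram}.
By Lemma~\ref{lem:pack}, the Gram matrix $\zb K=(K_{xy})$ of the states $\psi_x$
has unit diagonal and $\sum_{y\ne x}|K_{xy}|\le\frac38$.
Define the Hermitian matrix $\zb D$ by
\[
  D_{xx}:=\frac35,\qquad D_{xy}:=\frac{K_{xy}}{1-K_{xy}}\quad(x\ne y).
\]
Its off-diagonal absolute row sums are at most $\frac38\cdot\frac85=\frac35$.
The matrix $\zb K-\zb D$ has diagonal $\frac25$ and off-diagonal entries
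$-K_{xy}^2/(1-K_{xy})$, whose absolute row sums are at most $\frac9{40}$.
By Gershgorin's theorem both matrices are positive semidefinite.
Let $\zb K-\zb D$ be the Gram matrix of vectors $u_x$, and $\zb D$ that of vectors
$v_x$.

After the first round we apply an isometry with $\psi_x\mapsto u_x\oplus v_x$.
We then prepare $T$ new qubits coherently, in the state $\ket{0^T}$ on the first
summand and in the state $\psi$ on the second.
The second round produces
\[
  (u_x\otimes\ket{0^T})\oplus(v_x\otimes\psi_x).
\]
For $x\ne y$, the inner product of two such states is
$K_{xy}-D_{xy}+D_{xy}K_{xy}=0$.
Hence a measurement reveals $x$ with certainty.
\end{proof}

In a single round, the kernel itself has to be small at all differences of
phases.
The following theorem shows how many queries this takes in the worst case.

\begin{theorem}\label{thm:parallel}
For every $\X$ and $0<\eps\le\frac13$ we have
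\[
  Q^{\parallel}_E(\X)\le\frac{4M}{q},\qquad
  Q^{\parallel}_\eps(\X)\le\frac3q\Big\lceil\log_2\frac1\eps\Big\rceil .
\]
Conversely, let $a,M\in\N$ with $2a\le M$, and let $0<q\le\frac1{2M}$.
Then there is a set $\X$ of $M$ phases with minimal distance $q$ such that
\[
  Q^{\parallel}_\eps(\X)\ge\frac{a}{8\pi q}\qquad\text{for }0\le\eps\le64^{-a}.
\]
\end{theorem}

\begin{proof}
For $x\in\X$, consider the differences $y-x$, $y\in\X$, whose representatives lie
in $(0,\frac12]$.
Those in $(0,\frac12-\frac q2]$, together with their negatives, form a set $Z$ to
which Lemma~\ref{lem:zeros} applies.
At most one difference $z$ is left.
It exceeds $\frac14$, so $\cos2\pi t-\cos2\pi z$ has nonnegative Fourier
coefficients and vanishes at $\pm z$.
The product of all these factors over $x\in\X$ is even, nonzero, and of degree at
most $MN$.
It has nonnegative coefficients and vanishes at every nonzero difference of
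phases.
After normalisation and a shift of the frequencies it is a kernel \eqref{eq:gram}
with $T=2MN\le4M/q$.
The states $\psi_x$ are then orthogonal, which gives the first bound.

The Gram matrix $\zb K$ in the proof of Theorem~\ref{thm:adaptive} has all
eigenvalues at least $\frac58$.
Hence there are vectors $u_x$ and an isometry with
$\psi_x\mapsto2^{-1/2}e_x\oplus u_x$.
A measurement thus returns $x$ with probability $\frac12$ and reports failure
otherwise, cf.\ \cite{Ch}.
Running $\lceil\log_2(1/\eps)\rceil$ copies in parallel gives the second bound.

For the lower bound put $t_j:=q(1+j/a)$, and let $\X$ consist of the points
\[
  3jq,\quad 3jq+t_j\quad(0\le j<a),\qquad (3a+i)q\quad(0\le i<M-2a).
\]
They lie in $[0,\frac34]$ and have minimal distance $q$.
Consider a non-adaptive $T$-query algorithm with error $\eps\le64^{-a}$.
If $\Pi$ is the projection belonging to the output $x$, then for $y\ne x$
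\[
  |\langle\psi_x,\psi_y\rangle|\le\|\Pi\psi_y\|+\|(\mathrm{Id}-\Pi)\psi_x\|
  \le2\sqrt\eps .
\]
So $g:=\operatorname{Re}K$ satisfies $g(0)=1$, $|g(t_j)|\le2\sqrt\eps$, and
$|g^{(a)}|\le(2\pi T)^a$.
Let $l_0,\dots,l_{a-1}$ be the algebraic Lagrange polynomials for the nodes
$t_j$.
Since $\binom{2a-1}{a}\le\frac124^a$, we have
\[
  \sum_{j=0}^{a-1}|l_j(0)|
  =\sum_{j=0}^{a-1}\prod_{i\ne j}\frac{a+i}{|i-j|}
  \le\binom{2a-1}{a}\sum_{j=0}^{a-1}\binom{a-1}{j}\le\frac{8^a}4
\]
and
\[
  \frac1{a!}\prod_{j=0}^{a-1}t_j=\Big(\frac qa\Big)^a\binom{2a-1}{a}
  \le\frac12\Big(\frac{4q}a\Big)^a .
\]
The remainder formula for Lagrange interpolation at the point $0$ now gives
\[
  1\le\frac12\sqrt\eps\,8^a+\frac12\Big(\frac{8\pi Tq}{a}\Big)^a .
\]
The first term is at most $\frac12$, and therefore $8\pi Tq\ge a$.
\end{proof}

\begin{corollary}\label{cor:gap}
For $M\ge2$ and $0\le\eps\le\frac13$ we have, with absolute constants,
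\[
  \sup_{|\X|=M}\frac{Q^{\parallel}_\eps(\X)}{Q_\eps(\X)}
  =\Theta\Big(\min\Big\{M,\log\frac1\eps\Big\}\Big).
\]
Moreover, $Q^{\parallel}_E(\X)=O(Q_E(\X)^2)$ for every $\X$, and there are sets of
$M$ phases with $Q_E(\X)=O(M)$ and $Q^{\parallel}_E(\X)=\Omega(M^2)$.
\end{corollary}

\begin{proof}
Combine Theorems~\ref{thm:adaptive} and~\ref{thm:parallel}.
For the lower bound take
$a=\min\{\lfloor M/2\rfloor,\lfloor\log_{64}(1/\eps)\rfloor\}$.
If $a=0$, it suffices that the ratio is at least one.
The last two statements follow from $M\le1/q$ and from the choice $q=1/(2M)$,
respectively.
\end{proof}

\section{Applications}\label{sect:appl}
We apply Theorem~\ref{thm:inj} to the hidden subgroup problem and then note some
consequences for learning.

Let $G$ be a finite group and $R$ a finite abelian group with $|R|\ge|G|$.
A function $h:G\to R$ \emph{hides} the subgroup $H$ if $h(g)=h(g')$ is equivalent
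to $gH=g'H$.
The problem $\mathrm{HSP}_G$ is to find $H$ from the oracle
$\ket{g,s}\mapsto\ket{g,s+h(g)}$.

\begin{theorem}\label{thm:hsp}
Every finite group $G$ satisfies
\[
  Q_E(\mathrm{HSP}_G)\le10\log_2|G|+35,\qquad
  Q_E(\mathrm{HSP}_G)\le18\,Q_{1/3}(\mathrm{HSP}_G).
\]
\end{theorem}

\begin{proof}
We use the bounded-error test of \cite{EHK99} and include its short analysis.
For a subgroup $L$, let $P_L$ be the orthogonal projection of $\C^G$ onto the
functions which are constant on the cosets $gL$.
It is the average of the right translations by elements of $L$, so
$\operatorname{tr}(P_HP_L)=|G|\,|H\cap L|/(|H|\,|L|)$.
One query on the uniform superposition leaves the first register in the state
$\rho_H=\frac{|H|}{|G|}P_H$, and
$\operatorname{tr}(\rho_HP_L)=|H\cap L|/|L|$.

Prepare $\rho_H^{\otimes T}$ with $T=\lceil2\log_2|G|\rceil+6$ queries.
For all $g\in G$ in turn, measure the projection
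$P_{\langle g\rangle}^{\otimes T}$.
Output the set of accepted elements if it is a subgroup, and the trivial subgroup
otherwise.
On the initial state, an element $g\in H$ is accepted with certainty, and an
element $g\notin H$ with probability at most $2^{-T}$.
Let $E_1,\dots,E_{|G|}$ be the projections of the correct outcomes, and let $\Psi$
be a purification of $\rho_H^{\otimes T}$.
Then
\[
  \|\Psi-E_{|G|}\cdots E_1\Psi\|\le\sum_j\|\Psi-E_j\Psi\|
  \le|G|\,2^{-T/2}\le\frac18 .
\]
So the output is $H$ with probability at least $(\frac78)^2>\frac34$.
Its distribution depends only on $\rho_H$, and Theorem~\ref{thm:inj} gives
$Q_E(\mathrm{HSP}_G)\le5T$.

For the second bound, run an optimal algorithm with error $\frac13$ on
$\sigma\circ h$, where $\sigma$ is a uniformly random permutation of $R$.
Two queries to $h$ simulate one query to $\sigma\circ h$.
Two functions which hide the same subgroup differ by a permutation of $R$, so the
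output distribution depends only on $H$.
Theorem~\ref{thm:inj} applies again.
\end{proof}

For $G=\mathbb{Z}_2^n$, even bounded-error algorithms need $\Omega(n)$ queries
\cite{KNP}.
Hence the order $\log|G|$ is optimal in the worst case.
The second bound determines the exact complexity of each individual group, up to
a constant, by its bounded-error complexity.

Corollary~\ref{cor:id} makes every quantum algorithm for learning from membership
queries error-free.
For example, Kothari \cite{Ko} identifies a member of any set of $M$ strings of
length $n$, $n<M\le2^n$, with
\[
  O\Bigg(\sqrt{\frac{n\log_2M}{\log_2(n/\log_2M)+1}}\Bigg)
\]
queries and bounded error.
Belovs \cite{Be} finds $k$ defective items with $O(\sqrt k)$ quantum group tests
and bounded error.
Both bounds now hold for exact algorithms.
Furthermore, the general adversary bound, which characterises $Q_{1/3}$ up to a
constant \cite{LMRSS}, also characterises $Q_E$ for the identification of bit
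strings.

\section{Conclusion}\label{sect:concl}
A bounded-error identification algorithm defines a diagonally dominant kernel
matrix, and solving the associated interpolation problem removes the error at a
constant factor in the number of queries.
This fixes the worst-case exact query complexity of the hidden subgroup problem
at $\Theta(\log|G|)$.
For separated phases, the same principle shows that a second round of queries can
reduce the exact complexity quadratically, and that no larger gain is possible.

Our results count queries only.
The fixed unitaries involve the inverse of a large matrix, and we make no claim
about their circuit size.
We have not determined the best constants in Corollary~\ref{cor:id}, which lie
between $2$ and $5$, and between $2$ and $9$, respectively.
The factor $\log^2(2k)$ in Theorem~\ref{thm:cluster} is not matched by the lower
bound of order $\log k$ in Remark~\ref{rem:logk}.

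\end{document}
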